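\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\R}{\mathbf R}

\begin{document}

\title[Weakly modular groups and the Tits alternative]{Finite-dimensional weakly modular groups satisfy the Tits alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group acting geometrically on a weakly modular graph. We prove that every subgroup of $G$ is amenable or contains $F_2$. If $G$ also acts properly on a finite-dimensional contractible complex, then every finitely generated subgroup of $G$ is virtually nilpotent or contains $F_2$. The proof turns the finiteness of cone types into a local-to-global principle for almost geodesic sequences, which we apply to random walks. It works for any graph of bounded degree whose metric triangles are uniformly non-degenerate.
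\end{abstract}

\maketitle

\section{Introduction}

All graphs are connected, and we identify a graph $X$ with its vertex set, equipped with the path-metric $d$. We say that $X$ is \emph{weakly modular} if the following hold for all $p\in X$ and $n\geq 1$.
\begin{enumerate}[(i)]
\item Any two adjacent vertices at distance $n$ from $p$ have a common neighbour at distance $n-1$ from $p$.
\item Any two vertices at distance $n$ from $p$ with a common neighbour at distance $n+1$ from $p$ have a common neighbour at distance $n-1$ from $p$.
\end{enumerate}
A group is \emph{weakly modular} if it acts geometrically (that is, properly and cocompactly) on such a graph \cite{CCHO}. A group is \emph{finite-dimensional} if it acts with finite vertex stabilisers on a finite-dimensional contractible simplicial complex. For example, groups of finite virtual cohomological dimension are finite-dimensional. A group satisfies the \emph{Tits alternative} if each of its finitely generated subgroups is virtually solvable or contains the free group $F_2$ of rank two.

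We are motivated by the following questions, the first of which is part of \cite[Q~2.8]{Bes}.

\begin{question}\label{q:1}
Do biautomatic groups satisfy the Tits alternative?
\end{question}

\begin{question}\label{q:2}
Do weakly modular groups satisfy the Tits alternative?
\end{question}

The two questions are closely related. Coxeter groups, which are biautomatic by \cite{MOP} (dimension two) and \cite{OP1} (in general), satisfy the alternative because they are linear. Most of the other large families of biautomatic groups are weakly modular: cocompactly cubulated groups \cite{NR}, systolic groups \cite{JS}, and Helly groups \cite{CCGHO}. These include large-type Artin groups \cite{HO1} and Garside groups \cite{HO2}.

Earlier proofs of the alternative in nonpositive curvature rely on additional structure: \cite{SW} (hyperplanes), \cite{DHS} (actions on hyperbolic spaces), \cite{OP2} and \cite{OP3} (dimension two). A general weakly modular graph comes with none of these, and not even with a known combing.

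\smallskip

We will use only one feature of weak modularity. The \emph{interval} $I(x,y)$ is the set of vertices lying on geodesics from $x$ to $y$. The \emph{excess} of a sequence of vertices is
\[e(x_0,\ldots,x_m)=\sum_{i=1}^m d(x_{i-1},x_i)-d(x_0,x_m).\]
For an integer $\kappa\geq 1$, we say that $X$ is \emph{$\kappa$-confluent} if for all $y,z,p\in X$ there is
\[m\in I(y,z)\cap I(y,p)\quad\text{with}\quad d(z,m)\leq \kappa\, e(y,z,p).\]
In words, if $z$ almost lies on a geodesic from $y$ to $p$, then some geodesics from $y$ to $z$ and to $p$ agree until they get close to $z$. We call $X$ \emph{confluent} if this holds for some $\kappa$. Weakly modular graphs are confluent, and so are graphs with convex balls (Lemma~\ref{lem:triangles}). Our main result is the following.

\begin{thm}\label{thm:main}
Let $G$ be a finite-dimensional group acting geometrically on a confluent graph. Then each finitely generated subgroup of $G$ is virtually nilpotent or contains $F_2$. In particular, finite-dimensional weakly modular groups satisfy the Tits alternative.
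\end{thm}

If $G$ is also biautomatic, then `nilpotent' can be replaced by `abelian' by \cite{GS}. Theorem~\ref{thm:main} applies to bucolic groups \cite{BCCGO}, to groups acting geometrically on graphs with convex balls \cite{CCG}, and to the weakly modular families listed above, since all of these act geometrically on contractible complexes.

The free subgroups are produced with no assumption on dimension or cocompactness.

\begin{thm}\label{thm:vN}
Let $G$ be a group acting with finite vertex stabilisers on a confluent graph of bounded degree. Then $G$ is amenable or contains $F_2$. In particular, this holds for every subgroup of every weakly modular group.
\end{thm}

Thus no non-amenable torsion group and no non-amenable Tarski monster embeds in a weakly modular group. In Theorem~\ref{thm:vN} we cannot replace `amenable' by `virtually nilpotent', since the lamplighter group acts with finite vertex stabilisers on a product of two trivalent trees.

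Both theorems rest on a gap for the speed of random walks, which holds for arbitrary actions.

\begin{thm}\label{thm:speed}
For all $\Delta\geq 2$ and $\kappa\geq 1$ there is $0<\alpha<1$ with the following property. Let $G$ act on a $\kappa$-confluent graph $X$ of degree $\leq\Delta$, and let $o\in X$. Then one of the following holds.
\begin{enumerate}[(i)]
\item $G$ contains a copy of $F_2$ whose orbit map to $X$ is a quasi-isometric embedding.
\item Each random walk $(W_n)$ on $G$ with finitely supported symmetric step distribution satisfies $\E\, d(o,W_no)=O(n^{\alpha})$.
\end{enumerate}
\end{thm}

We do not settle Question~\ref{q:1}. As for Question~\ref{q:2}, what we leave undecided is only the structure of amenable subgroups of weakly modular groups that are not finite-dimensional. We know of no such group.

\medskip

\noindent\textbf{Organisation.} Section~\ref{sec:prel} collects elementary facts about excess and cones. The local-to-global principle, which is the heart of the argument, is proved in Section~\ref{sec:local}. In Section~\ref{sec:walks} we deduce Theorems~\ref{thm:speed} and~\ref{thm:vN}. In Section~\ref{sec:fill} we construct fillings of polynomial size, and in Section~\ref{sec:growth} we use them to prove Theorem~\ref{thm:main}.

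\section{Preliminaries}\label{sec:prel}

Excess is nonnegative, and $z\in I(y,p)$ exactly when $e(y,z,p)=0$. In that case both $I(y,z)$ and $I(z,p)$ lie in $I(y,p)$. The next remark will be used constantly.

\begin{rem}\label{rem:excess}
\begin{enumerate}[(a)]
\item Deleting any term of a sequence, including the first or the last one, does not increase the excess.
\item Moving one term by distance $r$ changes the excess by at most $2r$.
\item We have
\[e(p,x_0,\ldots,x_m)=e(p,x_0,x_m)+e(x_0,\ldots,x_m)=\sum_{i=0}^{m-1}e(p,x_i,x_{i+1}).\]
\end{enumerate}
Parts (a) and (b) follow from the triangle inequality, and part (c) from the definition.
\end{rem}

Three vertices form a \emph{metric triangle} if any two of the three intervals between them meet only in their common endpoint. Any vertices $y,z,p$ have a \emph{quasi-median} \cite[Ch.~2]{CCHO}. This is a metric triangle $y',z',p'$ such that
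\[e(y,y',z',z)=e(z,z',p',p)=e(y,y',p',p)=0.\]

\begin{lemma}\label{lem:triangles}
Suppose that the side lengths $a,b,c$ of each metric triangle in $X$, in any order, satisfy $a\leq\kappa(a+b-c)$. Then $X$ is $\kappa$-confluent. In particular, weakly modular graphs are $1$-confluent, and graphs with convex balls are $2$-confluent.
\end{lemma}

\begin{proof}
Let $y',z',p'$ be a quasi-median of $y,z,p$, and let $a=d(y',z')$, $b=d(z',p')$, $c=d(y',p')$. Then $y'\in I(y,z)\cap I(y,p)$ and
\[d(z,y')=d(z,z')+a\leq \kappa\big(2d(z,z')+a+b-c\big)=\kappa\, e(y,z,p).\]
In a weakly modular graph all metric triangles are equilateral \cite[Ch.~2]{CCHO}. In a graph with convex balls they are equilateral or have side lengths $2,2,1$ \cite{CCG}.
\end{proof}

From now on, $X$ is a $\kappa$-confluent graph of degree $\leq\Delta$. For $p,v\in X$, the \emph{cone} of $p$ at $v$ is
\[C(p,v)=\{x\in X\colon v\in I(p,x)\}.\]
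The following is Cannon's argument for the finiteness of cone types \cite{Can}, see also \cite{NS} and \cite{Lang}. For Cayley graphs it is the reason why the language of geodesics is regular.

\begin{lemma}\label{lem:cones}
There is $N=N(\Delta,\kappa)$ such that for each $v\in X$ there are at most $N$ distinct sets of the form $C(p,v)$.
\end{lemma}

\begin{proof}
The restriction of $d(p,\cdot)-d(p,v)$ to the ball of radius $2\kappa$ about $v$ is one of at most $N=(4\kappa+1)^{\Delta^{2\kappa+1}}$ functions. Suppose that $p$ and $q$ give the same function. By symmetry, it suffices to show that each $x\in C(p,v)$ lies in $C(q,v)$. We argue by induction on $d(v,x)$, the case $x=v$ being trivial.

Let $x^-\in I(v,x)$ be adjacent to $x$. Then $x^-$ lies in $C(p,v)$, and so in $C(q,v)$ by the inductive hypothesis. Thus $e(q,v,x)\leq 2$. By confluence, there is $m\in I(q,x)$ with $d(v,m)\leq 2\kappa$. Consequently,
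\begin{align*}
d(q,x)-d(q,v)&=d(q,m)-d(q,v)+d(m,x)\\
&=d(p,m)-d(p,v)+d(m,x)\geq d(p,x)-d(p,v)=d(v,x),
\end{align*}
and so $x\in C(q,v)$.
\end{proof}

\section{From local to global}\label{sec:local}

We fix the following constants, which depend only on $\Delta$ and $\kappa$:
\[k=N+1,\qquad M=4(1+4\kappa)^{k^2}+1,\qquad L=2M+2.\]

By Lemma~\ref{lem:cones}, there are only boundedly many places along a geodesic ray at which a backward extension of the ray can stop being geodesic. We need a version of this for almost geodesics, where the error $E$ may be arbitrarily large. It is essential that the bound does not depend on $E$. (The failure of the conclusion for long almost isometric cycles links it with the strong shortcut property of \cite{Hoda}.)

\begin{prop}\label{prop:ladder}
Let $x_0,\ldots,x_k,p_1,\ldots,p_k\in X$ satisfy $e(p_j,x_0,\ldots,x_j)\leq E$ for $j=1,\ldots,k$. Then there is $1\leq i<k$ with $e(p_i,x_0,\ldots,x_{i+1})\leq ME$.
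\end{prop}

\begin{proof}
We first construct vertices $y_k,y_{k-1},\ldots,y_0$, with $y_j$ close to $x_j$, such that
\begin{equation}\label{eq:exact}
y_{j-1}\in I(y_j,p_l)\quad\text{for all } 1\leq j\leq l\leq k.
\end{equation}
Let $y_k=x_k$. Given $y_j$, start with $z=x_{j-1}$. For $l=j,\ldots,k$ in turn, use confluence to move $z$ to a vertex of $I(y_j,z)\cap I(y_j,p_l)$ at distance $\leq\kappa\, e(y_j,z,p_l)$ from $z$. Once $z$ lies in $I(y_j,p_l)$, so does the whole interval $I(y_j,z)$, and hence later moves keep $z$ in $I(y_j,p_l)$. Let $y_{j-1}$ be the final position of $z$. Then \eqref{eq:exact} holds.

Suppose that before a given move all the vertices constructed so far, including $z$, are at distance $\leq r$ from the corresponding vertices $x_i$. By Remark~\ref{rem:excess}(a,b),
\[e(y_j,z,p_l)\leq e(p_l,x_{j-1},x_j)+4r\leq E+4r.\]
Thus after the move we can replace $r$ by $r+\kappa(E+4r)$, which multiplies $r+E$ by at most $1+4\kappa$. Initially $r=0$, and there are at most $k^2$ moves. Consequently, for all $j$ we have
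\[d(x_j,y_j)\leq R,\quad\text{where } R=(1+4\kappa)^{k^2}E.\]

By \eqref{eq:exact}, for each $l\geq 1$ we have $I(y_0,p_l)\subseteq I(y_1,p_l)\subseteq\cdots\subseteq I(y_l,p_l)$. Hence $y_l\in C(p_l,y_0)$. Since $k>N$, Lemma~\ref{lem:cones} gives $1\leq i<j\leq k$ with $C(p_i,y_0)=C(p_j,y_0)$. Thus $e(p_i,y_0,y_j)=0$, and so $e(p_i,x_0,x_j)\leq 4R$. By Remark~\ref{rem:excess}(a,c),
\[e(p_i,x_0,\ldots,x_{i+1})\leq e(p_i,x_0,x_j)+e(x_0,\ldots,x_j)\leq 4R+E=ME.\qedhere\]
\end{proof}

\begin{defin}
Let $E>0$. A sequence $x_0,\ldots,x_L$ is \emph{$E$-rigid} if each $p\in X$ with $e(p,x_0,x_1)\leq E$ satisfies $e(p,x_0,\ldots,x_L)\leq (L-1)E$.
\end{defin}

Rigidity is invariant under the automorphisms of $X$. It is also a self-reproducing condition, in the following sense.

\begin{lemma}\label{lem:global}
Let $x_0,x_1,\ldots$ be an infinite sequence. Suppose that for each $i$ the sequence $x_i,\ldots,x_{i+L}$ is $E$-rigid and $d(x_i,x_{i+1})\geq LE$. Then $d(x_0,x_m)\geq mE$ for all $m$.
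\end{lemma}

\begin{proof}
Let $a_i=e(x_0,x_i,x_{i+1})$, so that $a_0=0$. If $a_i\leq E$, then rigidity with $p=x_0$ and Remark~\ref{rem:excess}(c) give
\[a_i+a_{i+1}+\cdots+a_{i+L-1}\leq (L-1)E.\]
Thus all these terms are $\leq (L-1)E$, and at least one of the $L-1$ terms $a_{i+1},\ldots,a_{i+L-1}$ is $\leq E$. Inductively, $a_j\leq (L-1)E$ for all $j$. Therefore
\[d(x_0,x_{j+1})-d(x_0,x_j)=d(x_j,x_{j+1})-a_j\geq E.\qedhere\]
\end{proof}

An almost geodesic sequence need not be rigid. However, it is rigid at all but boundedly many scales.

\begin{lemma}\label{lem:scales}
Let $e(x_0,x_1,\ldots,x_{L^S})\leq E$. Then there are fewer than $k$ values $s\in\{0,\ldots,S-1\}$ for which the sequence $x_0,x_{L^s},x_{2L^s},\ldots,x_{L^{s+1}}$ is not $E$-rigid.
\end{lemma}

\begin{proof}
Suppose that rigidity fails for $s_1<\cdots<s_k$, as witnessed by vertices $p_1,\ldots,p_k$. Let $x'_j=x_{L^{s_j}}$. We have $e(p_j,x_0,x'_j)\leq E$, and so $e(p_j,x_0,x'_1,\ldots,x'_j)\leq 2E$ by Remark~\ref{rem:excess}(a,c). By Proposition~\ref{prop:ladder}, there is $i<k$ with $e(p_i,x_0,x'_{i+1})\leq 2ME$. By Remark~\ref{rem:excess}(a,c) again,
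\[e(p_i,x_0,x_1,\ldots,x_{L^{s_{i+1}}})\leq (2M+1)E=(L-1)E.\]
Since $s_i+1\leq s_{i+1}$, we can delete terms to obtain the same bound for the sequence $p_i,x_0,x_{L^{s_i}},\ldots,x_{L^{s_i+1}}$. This contradicts the choice of $p_i$.
\end{proof}

\section{Random walks}\label{sec:walks}

Let $G$ act on $X$, let $o\in X$, and let $\mu$ be a finitely supported symmetric probability measure on $G$. Let $W_n$ be the product of $n$ independent elements with distribution $\mu$. Choose $c\geq 1$ with $d(o,go)\leq c$ for all $g$ in the support of $\mu$. Set
\[\lambda(n)=\E\, d(o,W_no),\qquad \Lambda(n)=\max_{0\leq i\leq n}\lambda(i).\]
Both functions are subadditive, and $\Lambda$ is nondecreasing. The main step is the following. Random walks have been used to produce free subgroups before, for example in \cite{Aoun}, but here there is no boundary on which to play ping-pong.

\begin{prop}\label{prop:free}
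There are an integer $T\geq 3$ and $0<\varepsilon<1$, depending only on $\Delta$ and $\kappa$, with the following property. If for some $n$ we have $\Lambda(n)\geq c$ and $\Lambda(Tn)\geq (T-\varepsilon)\Lambda(n)$, then $G$ satisfies Theorem~\ref{thm:speed}(i).
\end{prop}

We will need a standard consequence of the maximal inequality of Ottaviani.

\begin{lemma}\label{lem:PZ}
Let $\Lambda=\Lambda(n)\geq c$ and suppose $\lambda(n)\geq\Lambda/2$. Then $\xi=d(o,W_no)$ satisfies $\Prob(\xi\geq\Lambda/4)\geq 1/4000$.
\end{lemma}

\begin{proof}
Let $Z=\max_{i\leq n}d(o,W_io)$. Stop the walk when its distance from $o$ first exceeds $8\Lambda$. By Markov's inequality, the steps remaining until time $n$ move it by at most $4\Lambda$ with probability $\geq 3/4$. Hence
\[\tfrac34\Prob(Z>8\Lambda)\leq\Prob(\xi>4\Lambda)\leq\tfrac14.\]
At the stopping time the distance from $o$ is at most $8\Lambda+c\leq 9\Lambda$. Thus the strong Markov property gives inductively $\Prob(Z>9j\Lambda)\leq 3^{-j}$. Consequently,
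\[\E\,\xi^2\leq (9\Lambda)^2\sum_{j\geq 0}(2j+1)3^{-j}=243\Lambda^2.\]
By the Paley--Zygmund inequality, $\Prob(\xi\geq\frac12\E\,\xi)\geq\frac14\cdot\frac14\cdot\frac1{243}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Fix a finite connected trivalent graph $\Gamma$ of girth $>L$. Let $P$ be the number of reduced oriented edge-paths of length $L$ in $\Gamma$. Choose positive integers $S,U$ with
\[\frac kS\leq\frac1{4P},\qquad \Big(1-\frac1{4000}\Big)^U\leq\frac1{4P},\]
and let $T=UL^S+1$ and $\varepsilon=\frac1{32LP}$. Write $\Lambda=\Lambda(n)$ and $E=\frac{\Lambda}{8L}$.

\smallskip

\noindent\textbf{Step 1: The walk is almost geodesic.}
There is $m\leq Tn$ with $\lambda(m)\geq(T-\varepsilon)\Lambda$. Since $\Lambda((T-1)n)\leq (T-1)\Lambda$, we have $m>(T-1)n$. By subadditivity,
\[\lambda((T-1)n)\geq\lambda(m)-\Lambda\geq(T-1-\varepsilon)\Lambda.\]
In particular $\lambda(n)\geq\Lambda/2$. Furthermore, for $z_i=W_{in}o$ we obtain
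\[\E\, e(z_0,\ldots,z_{T-1})=(T-1)\lambda(n)-\lambda((T-1)n)\leq\varepsilon\Lambda=\frac{E}{4P}.\]
Let $\mathcal A$ be the event that $e(z_0,\ldots,z_{T-1})\leq E$ and that $d(z_{i-1},z_i)\geq\Lambda/4$ for some $1\leq i\leq U$. These $U$ distances are independent. Thus Markov's inequality and Lemma~\ref{lem:PZ} give $\Prob(\mathcal A)\geq 1-\frac1{2P}$.

\smallskip

\noindent\textbf{Step 2: Choosing a scale.}
Let $x_i=z_{Ui}$ for $0\leq i\leq L^S$. Call a sequence $y_0,\ldots,y_L$ \emph{good} if it is $E$-rigid and $d(y_0,y_1)\geq LE$. On $\mathcal A$, for each $0\leq s<S$ we have
\[d(x_0,x_{L^s})\geq\Lambda/4-E\geq LE.\]
Hence on $\mathcal A$, by Lemma~\ref{lem:scales}, the sequence $x_0,x_{L^s},\ldots,x_{L^{s+1}}$ is good for all but fewer than $k$ values of $s$. Averaging over $s$, we find a fixed $s$ for which this sequence fails to be good with probability at most
\[\frac1{2P}+\frac kS<\frac1P.\]

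\smallskip

\noindent\textbf{Step 3: The free subgroup.}
Orient the edges of $\Gamma$, and assign to them independent random elements $g(f)\in G$ distributed as $W_{UL^sn}$. To the edge opposite to $f$ assign $g(f)^{-1}$, which has the same distribution, since $\mu$ is symmetric. A reduced edge-path $f_1\cdots f_L$ traverses $L$ distinct edges of $\Gamma$. Thus the sequence
\[o,\ g(f_1)o,\ \ldots,\ g(f_1)\cdots g(f_L)o\]
has the distribution considered in Step~2. There are $P$ such edge-paths, so for some choice of the elements $g(f)$ all these sequences are good. Fix such a choice.

Each reduced edge-path $f_1\cdots f_m$ in $\Gamma$ extends to an infinite one. By Lemma~\ref{lem:global}, the element $g(f_1)\cdots g(f_m)$ moves $o$ by at least $mE$. Consequently, the induced homomorphism $\pi_1(\Gamma)\to G$ is injective, and its orbit map is a quasi-isometric embedding. It remains to restrict to a free factor of rank two.
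\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Let $\alpha=\log(T-\varepsilon)/\log T$, and suppose that (i) fails. If $\Lambda(n)<c$ for all $n$, then there is nothing to prove. Otherwise, choose $n_0$ with $\Lambda(n_0)\geq c$. By Proposition~\ref{prop:free}, we have $\Lambda(T^jn_0)\leq(T-\varepsilon)^j\Lambda(n_0)$ for all $j\geq 0$. Since $\Lambda$ is nondecreasing, this gives $\Lambda(n)=O(n^\alpha)$.
\end{proof}

The passage from speed to almost invariant measures goes through entropy, as in \cite{KV} and \cite{EK}.

\begin{cor}\label{cor:reiter}
Let $H$ be a group not containing $F_2$ that acts on $X$ with finite vertex stabilisers. Suppose that $H$ has a finite symmetric generating set $\Sigma\ni 1$. Then there is $C$ such that for each $n\geq 1$ some probability measure $\nu$ supported on $\Sigma^n$ satisfies
\[\|h\nu-\nu\|_1\leq Cn^{-(1-\alpha)/2}\quad\text{for all } h\in\Sigma.\]
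\end{cor}

\begin{proof}
Let $\mu$ be uniform on $\Sigma$, let $\mu_m$ be its $m$-th convolution power, and let $\mathcal H_m$ be the entropy of $\mu_m$. Let $b$ be the order of the stabiliser of $o$. At most $b\Delta^r$ elements $g\in H$ satisfy $d(o,go)=r$. Thus the weights $\frac1{2b}(2\Delta)^{-d(o,go)}$ sum to at most $1$, and Gibbs' inequality gives
\[\mathcal H_n\leq\log(2b)+\lambda(n)\log(2\Delta).\]
This is $O(n^\alpha)$ by Theorem~\ref{thm:speed}. Hence there is $0\leq m<n$ with $\mathcal H_{m+1}-\mathcal H_m=O(n^{\alpha-1})$.

Since $\mu_{m+1}$ is the average of the measures $h\mu_m$ over $h\in\Sigma$, the difference $\mathcal H_{m+1}-\mathcal H_m$ is the average of the relative entropies of $h\mu_m$ with respect to $\mu_{m+1}$. By Pinsker's inequality, $\|h\mu_m-\mu_{m+1}\|_1=O(n^{-(1-\alpha)/2})$ for each $h\in\Sigma$, including $h=1$. We can thus take $\nu=\mu_m$.
\end{proof}

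\begin{proof}[Proof of Theorem~\ref{thm:vN}]
Suppose that $G$ does not contain $F_2$. By Corollary~\ref{cor:reiter} and Reiter's criterion, each finitely generated subgroup of $G$ is amenable. Hence so is $G$.
\end{proof}

\section{Fillings}\label{sec:fill}

A \emph{labelled complex} is a finite simplicial complex with a map from its vertex set to $X$. Its \emph{mesh} is the maximal distance between the labels of adjacent vertices. A \emph{refinement} is obtained by triangulating the simplices, compatibly on their faces, and labelling the new vertices. The goal of this section is the following.

\begin{prop}\label{prop:fill}
For all $j,r\geq 1$ there are $r',b$ such that the following holds for all $V\geq 2$. Consider a labelled triangulation of the sphere $S^{j-1}$ of mesh $\leq r$, with $\leq V$ simplices, and with the set of labels of diameter $\leq V$. Then it extends to a labelled triangulation of the $j$-ball of mesh $\leq r'$ with $\leq V^b$ simplices.
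\end{prop}

As in \cite{Ril}, we obtain the polynomial bound by repeatedly halving the mesh at a bounded cost. The control on the distance from $p$ in the following lemma is needed only for the induction.

\begin{lemma}\label{lem:refine}
For all $j\geq 0$ and $0<\eta<1$ there is $K=K(j,\eta)\geq 1$ with the following property. Let $p\in X$, let $\rho\geq K$, and let $Z$ be a labelled complex of dimension $\leq j$ and mesh $\leq\rho$. Then $Z$ has a refinement of mesh $\leq\eta\rho$ such that for each simplex $\tau$ of $Z$:
\begin{enumerate}[(a)]
\item $\tau$ is divided into $\leq K$ simplices, and is not divided if it has mesh $\leq\rho/K$;
\item the set of labels in $\tau$ has diameter $\leq K\rho$;
\item the maximal distance from $p$ to a label in $\tau$ does not increase.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $j$, the case $j=0$ being trivial. Let $K_0=K(j-1,\frac13)$, let $\eta'=\frac{\eta}{10K_0}$, and let $r=\lceil\eta'\rho\rceil$. We take $K\geq\max\{K(j-1,\eta'),1/\eta\}$ so large that $\rho\geq K$ implies $K_0\leq 3r$ and $r\leq 2\eta'\rho$. Below, `bounded' means bounded in terms of $j,\eta,\kappa$.

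Refine the $(j-1)$-skeleton of $Z$ using the inductive hypothesis for $\eta'$. Let $\tau$ be a $j$-simplex. If it has mesh $\leq\rho/K$, then its boundary was not divided, and we leave it intact. Otherwise, its refined boundary $\Sigma_0$ is a sphere of mesh $\leq r$ with a bounded number of simplices. Its labels $y_1,\ldots,y_a$ form a set whose diameter $R$ is at most a bounded multiple of $\rho$.

We first find a vertex $m$ lying in all the $I(p,y_i)$. Let $m_1=y_1$, and use confluence to choose $m_i\in I(p,m_{i-1})\cap I(p,y_i)$ for $i=2,\ldots,a$. Since $m_{i-1}\in I(p,y_1)$, we have
\[d(m_{i-1},m_i)\leq\kappa\, e(p,m_{i-1},y_i)\leq\kappa\, e(p,y_1,y_i)\leq 2\kappa R.\]
Then $m=m_a$ lies in all the $I(p,y_i)$, and $\ell=\max_i d(m,y_i)$ is at most a bounded multiple of $\rho$. Each vertex in the ball $B$ of radius $\ell$ about $m$ is at distance at most $d(p,m)+\ell=\max_id(p,y_i)$ from $p$. Thus (b) and (c) will hold if we fill $\Sigma_0$ using labels from $B$.

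Suppose that we have constructed a labelled sphere $\Sigma_i$ of mesh $\leq r$, with labels at distance $\leq\max\{\ell-ir,0\}$ from $m$. Move each label by $r$ along a geodesic towards $m$, stopping at $m$ if it is reached. The mesh is now $\leq 3r$. Apply the inductive hypothesis with $(\eta,\rho,p)$ replaced by $(\frac13,3r,m)$. We obtain a labelled sphere $\Sigma_{i+1}$ of mesh $\leq r$, with labels at distance $\leq\max\{\ell-(i+1)r,0\}$ from $m$.

Triangulate $\Sigma_i\times[0,1]$, with ends $\Sigma_i$ and $\Sigma_{i+1}$, by treating the prisms $\upsilon\times[0,1]$ in the order of increasing dimension. Each prism is coned from a new vertex, which gets the label of one of the vertices of $\upsilon$. The labels in a prism form a set of diameter at most
\[3K_0r+2r\leq 5K_0r\leq\eta\rho.\]
After $\lceil\ell/r\rceil$ steps, which is a bounded number, all the labels equal $m$. We then cone off the last sphere from a vertex labelled by $m$. This gives a triangulation of $\tau$ of mesh $\leq\eta\rho$ with a bounded number of simplices. Increasing $K$, we obtain (a) and (b).
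\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
Let $K=K(j,\frac12)$ and $r'=Kr$. Cone the sphere from a new vertex carrying one of its labels. This gives a ball of mesh $\leq V$ with $\leq 2V+1$ simplices. Apply Lemma~\ref{lem:refine} with $\eta=\frac12$ and $\rho=V,V/2,V/4,\ldots$ as long as $\rho\geq Kr$. By part (a), the boundary is never divided. We end with mesh $\leq r'$, and with at most $(2V+1)K^{1+\log_2V}$ simplices.
\end{proof}

\section{Polynomial growth}\label{sec:growth}

Let $G$ be a group acting geometrically on $X$, and acting with finite vertex stabilisers on a finite-dimensional contractible simplicial complex $Y$. Fix vertices $o\in X$ and $y_0\in Y$, and let $D=2\dim Y+1$.

\begin{lemma}\label{lem:simplices}
For $0\leq j\leq D$ and $g_0,\ldots,g_j\in G$ there are singular $j$-simplices $\sigma(g_0,\ldots,g_j)$ in $Y$ with the following properties.
\begin{enumerate}[(i)]
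\item We have $\sigma(gg_0,\ldots,gg_j)=g\,\sigma(g_0,\ldots,g_j)$ for all $g\in G$.
\item The $i$-th face of $\sigma(g_0,\ldots,g_j)$ is $\sigma(g_0,\ldots,\widehat{g_i},\ldots,g_j)$.
\item There are $b$ and a finite subcomplex $A\subseteq Y$, independent of the $g_i$, such that if $n\geq 2$ and the set of the $g_io$ has diameter $\leq n$, then the image of $\sigma(g_0,\ldots,g_j)$ is covered by $n^b$ translates of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $C_0$ such that each $u\in X$ is at distance $\leq C_0$ from $g_uo$, for some $g_u\in G$. Call a map from a labelled complex to $Y$ \emph{$A$-controlled} if each simplex is mapped into some $gA$, with $go$ at distance $\leq C_0$ from one of the labels of that simplex.

By induction on $j$, we construct the $\sigma(g_0,\ldots,g_j)$ together with labelled triangulations of their domains, equivariantly and compatibly with the faces. We require that the mesh is at most $r_j$, that the number of simplices is at most $n^{b_j}$ for $n$ as in (iii), and that the map is $A_j$-controlled. Here $r_j,b_j$ and the finite subcomplex $A_j\ni y_0$ depend only on $j$. Let $\sigma(g)=gy_0$, with label $go$.

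For $j\geq 1$, since $G$ acts freely on tuples, it suffices to consider the case $g_0=1$. The boundary of the domain is already triangulated, labelled, and mapped to $Y$. Its number of simplices is polynomial in $n$. So is the diameter of its set of labels, since for $j\geq 2$ the boundary is connected. By Proposition~\ref{prop:fill}, the triangulation and labelling extend to the interior, with mesh $\leq r_j$ and with $\leq n^{b_j}$ simplices.

Map each new vertex with label $u$ to $g_uy_0$. We extend the map over the new simplices one dimension at a time. Suppose that the map defined so far is $A$-controlled, and let $u$ be a label of a simplex of the next dimension. The boundary of that simplex is mapped into $g_uA'$, where $A'$ is the union of the finitely many $hA$ with $d(o,ho)\leq 2C_0+r_j$. Since $Y$ is contractible, $A'$ is null-homotopic in a finite subcomplex $A''\supseteq A'$. We can thus map the simplex into $g_uA''$, and the extension is $A''$-controlled. After $j$ such steps we obtain $A_j$.
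\end{proof}

We will use Gromov's overlap theorem.

\begin{thm}[\cite{Gro2}]\label{thm:overlap}
For each $D\geq 1$ there is $\theta>0$ with the following property. For each $J>D$ and each continuous map from the $D$-skeleton of a simplex with $J$ vertices to $\R^D$, some point lies in the images of at least $\theta\binom{J}{D+1}$ of the $D$-faces.
\end{thm}

Given a finitely supported probability measure $\nu$ on $G$ and an open simplex $\tau$ of $Y$, let $q_\nu(\tau)$ be the probability that the image of $\sigma(g_0,\ldots,g_D)$ meets $\tau$, where the $g_i$ are independent with distribution $\nu$.

\begin{cor}\label{cor:centre}
For each $\nu$ there is $\tau$ with $q_\nu(\tau)\geq\theta$.
\end{cor}

\begin{proof}
All the $\sigma(g_0,\ldots,g_D)$ with $g_i$ in the support of $\nu$ lie in a finite subcomplex $Y'\subseteq Y$. By general position, $Y'$ embeds in $\R^D$. Let $g_1,\ldots,g_J$ be independent with distribution $\nu$. By Lemma~\ref{lem:simplices}(ii), the simplices $\sigma(g_{i_0},\ldots,g_{i_D})$, for $i_0<\cdots<i_D$, fit together into a map from the $D$-skeleton of a simplex with $J$ vertices to $Y'$.

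For an open simplex $\tau$ of $Y'$, let $q_J(\tau)$ be the proportion of the $D$-faces whose image meets $\tau$. By Theorem~\ref{thm:overlap}, we always have $\max_\tau q_J(\tau)\geq\theta$. On the other hand, $q_J(\tau)$ has mean $q_\nu(\tau)$. Its variance is $O(1/J)$, since disjoint faces give independent events. As $Y'$ is finite, we conclude by letting $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $G$ acts geometrically on $X$, the graph $X$ has bounded degree and the vertex stabilisers are finite. Let $H\leq G$ be a subgroup not containing $F_2$, with a finite symmetric generating set $\Sigma\ni 1$. Below, $C_1,C_2,\ldots$ are constants independent of $R$.

Let $R\geq 1$. By Corollary~\ref{cor:reiter} and the triangle inequality, there are $n\leq C_1R^{2/(1-\alpha)}$ and a probability measure $\nu$ supported on $\Sigma^n$ with
\[\|h\nu-\nu\|_1\leq\frac{\theta}{2(D+1)}\quad\text{for all } h\in\Sigma^R.\]
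Let $\tau$ be as in Corollary~\ref{cor:centre}. By Lemma~\ref{lem:simplices}(i), for each $h\in\Sigma^R$ we have
\[q_\nu(h\tau)=q_{h^{-1}\nu}(\tau)\geq q_\nu(\tau)-(D+1)\|h^{-1}\nu-\nu\|_1\geq\frac\theta2.\]
Consequently, the expected number of $h\in\Sigma^R$ such that $\sigma(g_0,\ldots,g_D)$ meets $h\tau$ is at least $\frac\theta2|\Sigma^R|$.

By Lemma~\ref{lem:simplices}(iii), the image of $\sigma(g_0,\ldots,g_D)$ is covered by $C_2n^b$ translates of $A$. A translate of $A$ meets $h\tau$ only if it contains it. This happens for at most $C_3$ elements $h$, where $C_3$ is the number of the simplices of $A$ times the maximal order of their stabilisers. Therefore
\[\frac\theta2|\Sigma^R|\leq C_2C_3n^b\leq C_4R^{2b/(1-\alpha)}.\]
Thus $H$ has polynomial growth, and so it is virtually nilpotent by \cite{Gro1}. The last assertion of the theorem follows from Lemma~\ref{lem:triangles}.
\end{proof}

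\end{document}
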